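\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\hJ}{{\rm J}}
\newcommand{\hT}{{\rm T}}
\DeclareMathOperator*{\avg}{avg}

\title{High Moments of the Lerch Zeta Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper evaluates moments of the Lerch zeta function $\zeta(s,a,c)$ on the critical line.
It is shown that for almost every pair of real parameters $(a,c)$,
$$\int_0^T|\zeta(\tfrac12+it,a,c)|^{2k}\,dt\sim\Gamma(k+1)\,T(\log T)^k
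\qquad\text{for all real } 0<k<6 .$$
In particular the eighth and tenth moments are asymptotic to $24\,T(\log T)^4$ and
$120\,T(\log T)^5$. The result extends to the whole two-dimensional Hecke eigenspace
of Lagarias and Li. The proof writes the Lerch zeta function as a sum along the orbit of a
two-variable Hecke operator, bounds each term in $L^p$ by a constant for every $p<12$,
and approximates the sum by a martingale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $e(x)=e^{2\pi i x}$. For real parameters $0<a,c<1$ the series
\begin{equation}\label{101}
\zeta(s,a,c)=\sum_{n=0}^{\infty}\frac{e(na)}{(n+c)^s}
\end{equation}
converges when $\Re(s)>0$, and its sum is the {\em Lerch zeta function}.
Lagarias and Li \cite{LL} studied it, extended to the $(a,c)$-plane, as an eigenfunction
with eigenvalue $m^{-s}$ of the {\em two-variable Hecke operators}
$$
\hT_m(f)(a,c)=\frac1m\sum_{k=0}^{m-1}f\Big(\frac{a+k}{m},mc\Big).
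$$
Under natural periodicity and integrability conditions they found that the simultaneous
eigenfunctions form a two-dimensional space $\sE_s$. For $\Re(s)>0$ it is spanned by $\zeta$ and its reflection
$$
\hJ\zeta(s,a,c)=e(-a)\,\zeta(s,1-a,1-c)=\sum_{n\le-1}\frac{e(na)}{|n+c|^{s}} .
$$

These functions have a functional equation and a Hecke theory, but in general no Euler
product. We ask how they behave on the critical line, as measured by the moments
$$
M_k(T;a,c):=\int_0^T|\zeta(\tfrac12+it,a,c)|^{2k}\,dt .
$$
For almost all $(a,c)$ we obtain an asymptotic formula for every moment of order $2k<12$.

\subsection{Hecke operators and dyadic pieces}\label{sec11}

Fix a smooth function $w_0\ge0$, supported in $[\frac12,2]$, with $\sum_{j\in\ZZ}w_0(y/2^j)=1$
for $y>0$. With $s=\frac12+it$, put
\begin{equation}\label{102}
\Delta_j(a,c,t):=\sum_{n\in\ZZ}w_0\Big(\frac{n+c}{2^j}\Big)\frac{e(na)}{(n+c)^{s}} .
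\end{equation}
The operator $\hT_m$ sends $\sum_n f(n+c)e(na)$ to $\sum_n f(m(n+c))e(na)$. Hence
$$
\zeta(s,a,c)=\sum_{j\in\ZZ}\Delta_j,\qquad \Delta_j=2^s\,\hT_2(\Delta_{j+1}).
$$
By \cite[Theorem 2.1]{LL} the operator $2^s\hT_2$ is unitary on $L^2$ of the unit square.
So on the critical line the Lerch zeta function is a sum along one orbit of a unitary
operator. About $\log_2t$ terms matter, and they oscillate in $a$ at geometrically increasing
rates. If they behaved like independent bounded random variables, their sum would be Gaussian
with variance $\log t$. The difficulty is that $\Delta_j$ is an exponential sum, and the known
pointwise bounds for it are powers of $t$.

\subsection{Motivation and results}\label{sec12}

Lagarias and Li asked what the structures attached to the Lerch zeta function might reveal about
the Riemann hypothesis, and Lagarias \cite{Lag} went on to interpret these functions as Eisenstein
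series on the Heisenberg group. The Riemann hypothesis is false for most members of the family.
The Lindel\"of hypothesis is expected to hold for all of them \cite{GS}; it amounts to
$M_k(T;a,c)\ll T^{1+\epsilon}$ for every $k$. For generic parameters the Gaussian model predicts
the much more precise formula $M_k\sim\Gamma(k+1)T(\log T)^k$.

We prove this formula for $k<6$. The proof has three steps.
\begin{enumerate}
\item[(1)] We bound the twelfth moment over $(a,c,t)$ of $\Delta_j$, and of its shorter subsums, with a
loss of $T^\epsilon$. Twisted periodicity lets $c$ run over a long interval at no cost. This supplies the
third parameter needed for decoupling in $\RR^3$.
\item[(2)] A loss of $T^\epsilon$ would swamp the main term. We remove it entirely for every exponent
$p<12$, by an inequality that contracts when a sum is cut into shorter sums.
\item[(3)] We approximate $\sum_j\Delta_j$ by a martingale in the variable $a$. Its moments over $t$
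are then shown to be Gaussian, outside sets of parameters small enough for the Borel--Cantelli lemma.
\end{enumerate}

\subsection{Related work}\label{sec13}

The mean square of the Lerch zeta function was evaluated by Garunk\v{s}tis, Laurin\v{c}ikas and
Steuding \cite{GLS}. Higher moments have mainly been studied for the Hurwitz zeta function.
Sahay \cite{Sa} treated rational shifts. For shifts of irrationality exponent less than $3$, Heap and
Sahay \cite{HS} proved that the $2k$-th moment has order $T(\log T)^k$ when $0\le k\le2$.
The Gaussian conjecture is theirs, and their paper is the closest to this one; see also \cite{HSW}.
Gaussian behavior in the corresponding random model, an additively twisted random multiplicative function,
was shown in \cite{BNR} and \cite{SX}, the latter by a martingale argument.

For the Riemann zeta function the classical asymptotic formulas stop at the fourth moment. Upper bounds
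for moments up to the twelfth are given by Heath-Brown \cite{HB} and by de Faveri and Pandey \cite{dFP}.
Steuding and Tongsomporn \cite{ST} extended Bourgain's pointwise exponent $13/84$ \cite{Bo} to Lerch zeta functions.

Several ideas below are borrowed. Step (1) combines the decoupling theorem of Bourgain, Demeter and
Guth \cite{BDG}, the iteration of Pramanik and Seeger \cite{PS}, and the Farey dissection of the second
derivative used by Bombieri and Iwaniec \cite{BI}. Step (2) uses the $L^4$ orthogonality argument of
C\'ordoba and Fefferman (see \cite{Co}). It also uses two devices from the high--low method of Guth, Maldague and
Wang \cite{GMW}: cutting off large amplitudes, and splitting a square function by frequency.
Step (3) uses long and short blocks as in Philipp and Stout \cite{PSt}, and Lindeberg's replacement method.

\section{Main Results}\label{sec2}

\subsection{Moments of almost all Lerch zeta functions}

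The main result is proved in Section \ref{sec6}.

\begin{theorem}\label{th21}{\rm (Gaussian Moments)}
For almost every $(a,c)\in(0,1)^2$ the following holds. For all real $0<k<6$,
$$
\int_0^T|\zeta(\tfrac12+it,a,c)|^{2k}\,dt\sim\Gamma(k+1)\,T(\log T)^k\qquad(T\to\infty).
$$
For $k=3,4,5$ the relative error is $O_{a,c}\big((\log T)^{-1/800}\big)$.
\end{theorem}

\subsection{The Lerch eigenspace}

Let $\sN$ denote a standard complex Gaussian variable, so that $\EE|\sN|^{2k}=\Gamma(k+1)$.
The two generators of $\sE_s$ behave like independent copies of $\sN$.

\begin{theorem}\label{th22}{\rm (Moments on the Lerch Eigenspace)}
For almost every $(a,c)\in(0,1)^2$ the following hold.
\begin{itemize}
\item[(i)] For $t$ uniform in $[0,T]$, the pair $(\log T)^{-1/2}(\zeta,\hJ\zeta)(\frac12+it,a,c)$
converges in distribution to a pair of independent copies of $\sN$.
\item[(ii)] For all $(A_+,A_-)\in\CC^2\smallsetminus\{0\}$ and all real $0<k<6$,
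$$
\int_0^T\big|(A_+\zeta+A_-\hJ\zeta)(\tfrac12+it,a,c)\big|^{2k}dt
\sim\Gamma(k+1)\big(|A_+|^2+|A_-|^2\big)^k\,T(\log T)^k .
$$
\end{itemize}
\end{theorem}

This includes the functions $L^{\pm}=\zeta\pm\hJ\zeta$ that occur in the functional equations.

\subsection{A mean value bound with no loss}

Both theorems rest on the following estimate, proved in Sections \ref{sec4} and \ref{sec5}.

\begin{theorem}\label{th23}{\rm (Uniform Bound for Dyadic Pieces)}
Let $2\le p<12$. For all $T\ge2$ and all $j$ with $1\le2^j\le T$,
$$
\frac1T\int_T^{2T}\!\!\int_0^1\!\!\int_0^1|\Delta_j(a,c,t)|^p\,da\,dc\,dt\ll_p1 .
$$
\end{theorem}

\paragraph{\bf Notation.}
The number $T$ is always large, and $L=\log T$. We write $\Omega$ for $[0,1]^2\times[T,2T]$ with normalized
Lebesgue measure, $\EE$ for the mean over $\Omega$, and $\EE_t$ for the mean over $t\in[T,2T]$ alone.
Implied constants may depend on $p$, on $\epsilon$, and on fixed smooth cutoff functions.

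\section{Dyadic Pieces and Auxiliary Inequalities}\label{sec3}

\subsection{The functional equation for a dyadic piece}

Poisson summation exchanges $a$ with $c$, and long sums with short ones.

\begin{lemma}\label{le31}
Let $M=2^j\ge1$ and $(a,c,t)\in\Omega$.
\begin{itemize}
\item[(i)] If $M\le T^2$ then, for some $\omega$ with $|\omega|=1$,
$$
\Delta_j=\omega\sum_{l+a>0}w_0\Big(\frac{t}{2\pi M(l+a)}\Big)\frac{e(-lc)}{(l+a)^{1/2-it}}+O(T^{-1/2}).
$$
\item[(ii)] If $a,c\in[\eta,1-\eta]$ with $\eta>0$ fixed, then
$\zeta(\frac12+it,a,c)=\sum_{1\le2^j\le T}\Delta_j+O_\eta(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Poisson summation gives
$$
\Delta_j=e(-ac)\sum_{l\in\ZZ}e(-lc)\,I(l+a),\qquad I(v)=\int w_0(y/M)\,y^{-1/2-it}e(vy)\,dy .
$$
For the $O(1+T/M)$ values $v=l+a$ in $[T/100M,\,T/M]$, stationary phase at $y=t/2\pi v$ gives
$$
I(v)=\omega_t\,w_0\Big(\frac{t}{2\pi Mv}\Big)v^{-1/2+it}+O(M^{1/2}T^{-3/2}),
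$$
where $\omega_t$ has modulus one and depends only on $t$. For all other $v$, two integrations by parts give
$I(v)\ll M^{1/2}(T+M|v|)^{-2}$. Summing the errors proves (i).

In (ii), the terms with $j<0$ contribute at most $c^{-1/2}$. By (i), each of the $O_\eta(1)$ terms with
$T<M\le T/\eta$ is $O_\eta(1)$. If $M>T/\eta$ then every $v$ has $|v|\ge\eta>T/M$, so $\Delta_j\ll_\eta M^{-3/2}$.
\end{proof}

For a smooth function $w$ supported in $[\frac18,8]$, put
$$
F_{N,w}(a,c,t):=N^{-1/2}\sum_{n\in\ZZ}w\Big(\frac{n+c}{N}\Big)e(na)(n+c)^{-it}.
$$
The next two sections prove the following.

\begin{prop}\label{pr32}
For $4<p<12$ there is an integer $m$ such that
$\|F_{N,w}\|_{L^p(\Omega)}\ll\|w\|_{C^m}$ for $1\le N\le T^{1/2}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th23}, assuming Proposition \ref{pr32}]
We may take $p>4$. If $M=2^j\le T^{1/2}$, the proposition applies directly. Otherwise let
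$N=T/2\pi M\le T^{1/2}$ and use Lemma \ref{le31}(i). If $N<1$, the sum there has $O(1)$ terms, each $O(1)$.

Suppose $N\ge1$. The sum is supported on $N/2\le l+a\le4N$. Choose a smooth $w_1$, supported in
$[\frac18,8]$ and equal to $1$ on $[\frac12,4]$, and write $w_0(u)=\int\tilde w(\tau)u^{-i\tau}d\tau$ with
$\tilde w$ a Schwartz function. The complex conjugate of the sum is
$$
\int\tilde w(\tau)(t/T)^{-i\tau}F_{N,w_\tau}(c,a,t)\,d\tau,\qquad w_\tau(u)=w_1(u)u^{-1/2+i\tau}.
$$
Since $\|w_\tau\|_{C^m}\ll(1+|\tau|)^m$, Minkowski's inequality finishes the proof.
\end{proof}

\subsection{Three known inequalities}

Let $\gamma$ be a smooth curve in $\RR^3$, defined on a compact interval, with
$\det(\gamma',\gamma'',\gamma''')\neq0$. To a subinterval $J$ of length $\delta$ with left endpoint $u_J$
attach the box
$$
\Pi_J(C)=\Big\{\gamma(u_J)+\sum_{i=1}^3y_i\gamma^{(i)}(u_J):\ |y_i|\le C\delta^i\Big\}.
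$$
For $C$ large enough in terms of $\gamma$, it contains the $\delta^3$-neighborhood of $\gamma(J)$.

{\em Decoupling.} Cut any subinterval into $K$ equal intervals $J$. If each $f_J$ has Fourier transform
supported in $\Pi_J(C)$, then
\begin{equation}\label{dec}
\Big\|\sum_Jf_J\Big\|_{L^{12}(\RR^3)}\ll_{\gamma,C,\epsilon}K^\epsilon\Big(\sum_J\|f_J\|_{L^{12}(\RR^3)}^2\Big)^{1/2}.
\end{equation}
For $\gamma(u)=(u,u^2,u^3)$ this is the theorem of \cite{BDG}. For general curves, uniformly in their $C^4$ norm and
in a lower bound for the determinant, see \cite[Section 3]{GLYZ}. Uniformity in the subinterval follows by affine rescaling.

{\em Mean values} \cite{MV}. If the real numbers $\lambda_n$ are $\delta$-separated, then
\begin{equation}\label{mv}
\EE_t\Big|\sum_nb_ne^{i\lambda_nt}\Big|^2\ll\Big(1+\frac1{\delta T}\Big)\sum_n|b_n|^2 .
\end{equation}

{\em Martingales} \cite[Theorem 21.1]{Bu}. Let $\Phi$ be continuous and nondecreasing on $[0,\infty)$, with $\Phi(0)=0$ and
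$\Phi(2x)\le C\Phi(x)$. If $d_i$ are martingale differences for a filtration $(\sF_i)$, then
\begin{equation}\label{bu}
\EE\,\Phi\Big(\Big|\sum_id_i\Big|\Big)\ll_C
\EE\,\Phi\Big(\Big(\sum_i\EE(|d_i|^2\mid\sF_{i-1})\Big)^{1/2}\Big)+\sum_i\EE\,\Phi(|d_i|).
\end{equation}
The complex case follows from the real one by taking real and imaginary parts.

\section{Twelfth Moment of Short Sums}\label{sec4}

In this section and the next, $1\le N\le T^{1/2}$ and $w$ is smooth and supported in $[\frac18,8]$. We assume
$\|w\|_{C^m}\le1$, with $m$ as large as the argument requires. For an integer $H\ge1$ and $x\in\RR$ put
$$
S_H(a,x,t):=\sum_{0\le h<H}w\Big(\frac{x+h}{N}\Big)e(ah)(x+h)^{-it}.
$$
The single variable $x$ records both the parameter $c$ and the starting point of the sum.

\begin{prop}\label{pr41}
If $NT^{-1/100}\le H\le N$, then
$$
\frac1{NT}\int_{T/2}^{3T}\!\int_\RR\int_0^1|S_H|^{12}\,da\,dx\,dt\ll T^\epsilon H^6 .
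$$
\end{prop}

\subsection{A Farey partition}

Let $\ell=\lceil NT^{-1/3}\rceil$, so that $\ell^3\le8N$. On an interval of length $\ell$ near $y$, the phase
$-\frac t{2\pi}\log y$ is essentially a quadratic polynomial with leading coefficient
$$
\varphi(y,t)=\frac{t}{4\pi y^2}.
$$
For $\xi\in\RR$ let $q(\xi)$ be the least denominator of a fraction with $|\xi-b/q|\le1/8q\ell$. Dirichlet's theorem gives
$q(\xi)\le8\ell$. For each power of two $Q\le8\ell$, let $\psi_Q$ be the indicator of
$\{\xi:Q\le q(\xi)<2Q\}$ convolved with a smooth bump of mass one and radius $(8\ell)^{-2}$. Then
$\sum_Q\psi_Q=1$ and $\psi_Q^{(i)}\ll_i\ell^{2i}$. Every point of the support of $\psi_Q$ lies within $1/4q\ell$ of
a reduced fraction $b/q$ with $Q\le q<2Q$ and $q\le8\ell$.

Fix $Q$. Choose a smooth $\chi$, supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,3]$, and put
$$
W(y,t)=\chi(t/T)\,w(y/N)\,\psi_Q(\varphi(y,t)),\qquad
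\tilde S_H=\sum_{0\le h<H}W(x+h,t)\,e(ah)(x+h)^{-it},
$$
$$
D(H)=H^{-1/2}\Big(\frac1{NT}\int_\RR\int_\RR\int_0^1|\tilde S_H|^{12}\,da\,dx\,dt\Big)^{1/12}.
$$
There are $O(L)$ values of $Q$, so it suffices to prove $D(H)\ll T^\epsilon$.

For each integer $K\ge1$ we have
\begin{equation}\label{401}
\tilde S_{KH}(a,x,t)=\sum_{0\le i<K}e(aiH)\,\tilde S_H(a,x+iH,t),
\end{equation}
and all terms on the right have the same $L^{12}$ norm. Shortening a sum is a Fourier projection in $a$, which is
bounded on $L^{12}$ by the theorem of M.~Riesz. These two facts give, for all $H,H'$,
\begin{equation}\label{402}
D(H)\ll\max(H/H',H'/H)^{1/2}D(H').
\end{equation}

\subsection{One decoupling step}

Fix a small $\kappa>0$ and let $K=\lceil T^\kappa\rceil$. Implied constants may depend on $\kappa$.

\begin{lemma}\label{le42}
If $K$ divides $H$ and $K^2\ell\le H\le NK^{-6}$, then $D(H)\ll K^\kappa D(H/K)+T^{-1}$.
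\end{lemma}

\begin{proof}
Put $\delta=H/N\le K^{-6}$ and $u=h/H$. Note that $T\delta^3\ge(H/\ell)^3\ge K^6$. Every term of $\tilde S_H$ vanishes
unless $N/9\le x\le8N$ and $T/4\le t\le4T$. Taylor's formula gives
$$
ah-\frac t{2\pi}\log(x+h)=-\frac t{2\pi}\log x+z_1u+z_2u^2+z_3u^3+R,
$$
where
$$
z_1=H\Big(a-\frac t{2\pi x}\Big),\qquad z_2=\frac{tH^2}{4\pi x^2},\qquad z_3=-\frac{tH^3}{6\pi x^3}.
$$
We use $z=(z_1,z_2,z_3)$ as coordinates. The map $(x/N,t/T)\mapsto(z_2/T\delta^2,z_3/T\delta^3)$ is a fixed
diffeomorphism, so the Jacobian has constant order of magnitude on the region considered.

Both $R$ and $\partial_u^2R$ equal $T\delta^4$ times a function of $(x/N,t/T)$ with bounded derivatives.
Their derivatives of order $i\ge1$ in $(z_2,z_3)$ are therefore
$O(T\delta^4(T\delta^3)^{-i})=O(K^{-6i})$. The same bound $O(K^{-6i})$ holds for $\chi(t/T)w((x+h)/N)$. Finally,
$$
\ell^2\varphi(x+h,t)=(\ell/H)^2\big(z_2+3z_3u+\tfrac12\partial_u^2R\big)
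$$
has derivatives $O(K^{-4i})$, since $\ell/H\le K^{-2}$. We conclude that
$$
|\tilde S_H|=\Big|\sum_{0\le h<H}V_h(z_2,z_3)\,e(z_1u+z_2u^2+z_3u^3)\Big|,
$$
where $V_h=W(x+h,t)e(R)$ has derivatives $O_i(K^{-4i})$ of every order $i$.

This sum has period $H$ in $z_1$. Multiply it by a fixed smooth bump function of $z_1/HK^4$ that equals $1$ on $[0,1]$.
The new amplitudes satisfy the same derivative bounds and have supports of volume $T^{O(1)}$. So, by integration by parts and
the Hausdorff--Young inequality, we may cut off their Fourier transforms to the ball of radius $K^{-3}$. The error in $L^{12}$ is
$O(T^{-A})$ for any fixed $A$.

Now apply \eqref{dec} to the curve $(u,u^2,u^3)$, with $[0,1)$ cut into $K$ intervals. Then remove the cutoffs and return to the variables
$(a,x,t)$. The $K$ pieces are translates of $\tilde S_{H/K}$, as in \eqref{401}, and the lemma follows.
\end{proof}

\subsection{One Farey arc}

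We stop decoupling at the length $H_Q:=\lceil\ell^3/Q^2\rceil$. Note that $\ell/64\le H_Q\ll N$.

\begin{lemma}\label{le43}
If $H\le H_Q$, then $|\tilde S_H|\ll(LH_Q)^{1/2}$ for all $(a,x,t)$.
\end{lemma}

\begin{proof}
If $\ell=1$ then $H_Q=1$ and the bound is trivial. So let $\ell\ge2$. Then $|\partial_y\varphi|\asymp\ell^{-3}$ for
$y\asymp N$ and $t\asymp T$. Over the relevant part of the sum $\varphi$ varies by $O(Q^{-2})$, so only $O(1)$ fractions $b/q$ are involved.

Fix one of them. Cut the range of $y=x+h\in[N/8,8N]$ on which $|\varphi(y,t)-b/q|\le1/4q\ell$ into intervals of length $\ell$, the last possibly shorter.
Consider the interval starting at $y_0$, and put
$$
\varphi_0=\varphi(y_0,t),\qquad\theta=|\varphi_0-b/q|,\qquad r=1+\ell^2\theta\ll\ell/q .
$$
On this interval $W$ has variation $O(1)$. So does the difference between the phase and its quadratic Taylor polynomial.
By partial summation and Weyl differencing, the square of the sum over the interval is
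$$
\ll\ell+\sum_{1\le d\le2\ell}\min(\ell,\|d\varphi_0\|^{-1}),
$$
where $\|\cdot\|$ is the distance to $\ZZ$. Here $d\theta\le1/2q$.

If $q\nmid d$ then $\|d\varphi_0\|\ge\frac12\|db/q\|$, and these terms contribute $O(\ell L)$. If $q\mid d$ then
$\|d\varphi_0\|=d\theta$, and these terms contribute $O(\min(\ell^2/q,L/q\theta))$. As $qr\ll\ell$, the sum over the interval is
$O(L^{1/2}\ell(qr)^{-1/2})$.

The values of $r$ for the different intervals fall $O(1)$ times in each unit interval. The total is therefore
$O(L^{1/2}\ell q^{-1/2}(\ell/q)^{1/2})=O((LH_Q)^{1/2})$.
\end{proof}

\subsection{Proof of Proposition \ref{pr41}}

The sum $\tilde S_{H_Q}$ is supported where $|x|\ll N$, so Lemma \ref{le43} gives $D(H_Q)\ll L^{1/2}$.

Suppose first that $H\ge H_Q$. If $H\le K^{10}H_Q$, then \eqref{402} gives $D(H)\ll T^{O(\kappa)}$.
Otherwise use \eqref{402} to pass to the largest power of $K$ not exceeding $HK^{-6}$. Apply Lemma \ref{le42} for as long as
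the length exceeds $K^3H_Q$, which is at least $K^2\ell$. This takes at most $1/\kappa$ steps. A last use of
\eqref{402} again gives $D(H)\ll T^{O(\kappa)}$. Here the constant in the exponent is absolute, and $\kappa$ is arbitrary.

Now suppose that $H<H_Q$. Then $\ell\ge2$ and
$$
NT^{-1/100}\le H<\ell^3/Q^2\le8N^3/TQ^2 .
$$
It follows that $Q\ll T^{1/200}$, $H_Q\ll T^{1/100}H$ and $\ell\gg T^{16/100}$.
The support of $\psi_Q$ has measure $O(Q/\ell)$ in each unit interval, and $\varphi$ ranges over an interval of length $\asymp T/N^2\ge1$.
Hence $\iint|W|^2\,dy\,dt\ll NTQ/\ell$. Lemma \ref{le43} and Parseval's identity in $a$ give
$$
D(H)^{12}\ll H^{-6}(LH_Q)^5\cdot HQ/\ell\ll L^5\,T^{5/100+1/200-16/100}\ll1 .
$$
This proves the proposition. \qed

\section{Removal of the Factor $T^\epsilon$}\label{sec5}

\subsection{A contraction inequality}

Consider the curve $\gamma(u)=(u,\log u,1/u)$ on $[\frac1{20},10]$, for which
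$\det(\gamma',\gamma'',\gamma''')=2u^{-6}$. Let $\sU$ be a $1/N$-separated subset of this interval, let $|b_u|\le1$, and let
$\Psi$ be a Schwartz function on $\RR^3$. For a half-open interval $I\subset[\frac1{20},10]$ put
$$
G_I(z)=\sum_{u\in\sU\cap I}b_u\,e(z\cdot\gamma(u)),\qquad f_I=(N|I|)^{-1/2}\,\Psi G_I .
$$
In this subsection norms are taken on $\RR^3$.

\begin{lemma}\label{le51}{\rm (Contraction)}
Let $4<p<12$. There are an integer $K\ge2$ and a constant $C$, depending only on $p$, with the following property.
Let $I$ be cut into $K$ intervals $J$ of length $\delta\ge1/N$, and let $\hat\Psi$ be supported where
\begin{equation}\label{501}
|\xi|\le\delta^3,\qquad|\xi_1|,|\xi_2|\le\delta/8N .
\end{equation}
Then
$$
\|f_I\|_p^p\le C\|\Psi\|_p^p+\tfrac12\avg_J\|f_J\|_p^p ,
$$
where $\avg_J=K^{-1}\sum_J$.
\end{lemma}

\begin{proof}
We take $K$ large, so $\delta$ is small. Implied constants do not depend on $K$. Put $\mu=\avg_J\|f_J\|_p^p$, and note that
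$f_I=K^{-1/2}\sum_Jf_J$.

By \eqref{501}, $\hat f_J$ is supported in $\Pi_J(C_0)$ with $C_0$ absolute. Choose $\phi_J$
with $\|\phi_J\|_1\ll1$ such that $\hat\phi_J$ equals $1$ on $\Pi_J(C_0)$ and is supported in $\Pi_J(2C_0)$. Define
$$
g=\avg_J\,|f_J|^2*|\phi_J| .
$$

{\em Step 1: the square function.} We claim that for some $\theta=\theta(p)>0$,
\begin{equation}\label{502}
\int g^{p/2}\ll\|\Psi\|_p^p+K^{-\theta}\mu .
\end{equation}
Separating the diagonal terms gives $|f_J|^2=\alpha_J|\Psi|^2+U_J$ with $0\le\alpha_J\le2$.
Each point $\xi$ in the support of $\hat U_J$ satisfies
$$
|\xi_1-(u-u')|\le\delta/4N,\qquad|\xi_2-(\log u-\log u')|\le\delta/4N
$$
for some distinct $u,u'\in\sU\cap J$. As $|u-u'|\ge1/N$, this support lies in a double wedge
$|\xi_2-\xi_1/u_J|\le C_1\delta|\xi_1|$, with $C_1$ absolute. Almost every point of $\RR^3$ lies in $O(1)$ of these wedges.

Let $P_J$ be the Fourier projection onto the wedge. It is a combination of the identity and a product of two directional Hilbert transforms,
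so it is bounded on $L^p$ uniformly in $J$. Consider the map $(h_J)\mapsto\avg_JP_Jh_J$, from the norm
$(\avg_J\|h_J\|_r^r)^{1/r}$ to $L^r$. Its norm is $O(K^{-1/2})$ for $r=2$, by Plancherel's theorem, and $O(1)$ for $r=p$.
By the Riesz--Thorin theorem its norm for $r=p/2$ is bounded by a negative power of $K$. Applying this to
$h_J=U_J*|\phi_J|=P_Jh_J$ proves \eqref{502}.

{\em Step 2: splitting by amplitude.} Let $\eta=\theta/100$. For $\lambda>0$ write $f_J=f_J*\phi_J=v_J+v_J'$, where
$$
v_J=\big(f_J1_{|f_J|\le\lambda K^{-\eta}}\big)*\phi_J,\qquad v_J'=\big(f_J1_{|f_J|>\lambda K^{-\eta}}\big)*\phi_J .
$$
Put $v_\lambda=K^{-1/2}\sum v_J$ and $v_\lambda'=K^{-1/2}\sum v_J'$, so that $f_I=v_\lambda+v_\lambda'$.
Chebyshev's inequality, applied to the set where $|f_I|>2\lambda$, gives
\begin{equation}\label{503}
\|f_I\|_p^p\ll\int_0^\infty\lambda^{p-13}\|v_\lambda\|_{12}^{12}\,d\lambda+\int_0^\infty\lambda^{p-5}\|v_\lambda'\|_4^4\,d\lambda .
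\end{equation}

{\em Step 3: small amplitudes.} By \eqref{dec} and the inequalities of H\"older and Young,
$$
\|v_\lambda\|_{12}^{12}\ll K^{12\epsilon}\avg_J\int_{|f_J|\le\lambda K^{-\eta}}|f_J|^{12}.
$$
As $p<12$, the first integral in \eqref{503} is $O(K^{12\epsilon-\eta(12-p)}\mu)$. We choose $\epsilon=\eta(12-p)/24$.

{\em Step 4: large amplitudes.} The sets $\Pi_J(2C_0)+\Pi_{J'}(2C_0)$ have bounded overlap. Indeed, the first two coordinates of a point
in such a set are $y+y'$ and $\log(yy')+O(\delta^2)$, where $y=u_J+O(\delta)$ and $y'=u_{J'}+O(\delta)$. These coordinates determine $|y-y'|$ up to $O(\delta)$.
Plancherel's theorem, applied to $(v_\lambda')^2$, now gives
$$
\|v_\lambda'\|_4^4\ll\int g_\lambda^2,\qquad g_\lambda:=\avg_J|v_J'|^2 .
$$
By the Cauchy--Schwarz inequality $g_\lambda\ll g$ pointwise. Splitting at the level $g=\lambda^2K^{-p\eta}$, we get
$$
\|v_\lambda'\|_4^4\ll\lambda^2K^{-p\eta}\avg_J\int_{|f_J|>\lambda K^{-\eta}}|f_J|^2+\int_{g>\lambda^2K^{-p\eta}}g^2 .
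$$
As $p>4$, the second integral in \eqref{503} is
$$
\ll K^{-2\eta}\mu+K^{p(p-4)\eta/2}\int g^{p/2}\ll K^{48\eta}\|\Psi\|_p^p+(K^{-2\eta}+K^{48\eta-\theta})\mu ,
$$
by \eqref{502}. Every coefficient of $\mu$ is a negative power of $K$, so it suffices to take $K$ large.
\end{proof}

\subsection{Proof of Proposition \ref{pr32}}

We may assume $N\ge16$. Let $K$ now be the constant of Lemma \ref{le51}, and let $H_0$ be the largest power of $K$ not exceeding $N/16$.
Then $N^{1/2}F_{N,w}$ is a sum of $O(1)$ nonzero terms $e(an)S_{H_0}(a,c+n,t)$, where $n$ runs over any one residue class modulo $H_0$.
Averaging over the class and over $c$, we obtain
\begin{equation}\label{504}
\|F_{N,w}\|_{L^p(\Omega)}^p\ll\frac{H_0^{-p/2}}{NT}\int_T^{2T}\!\int_{N/16}^{8N}\int_0^1|S_{H_0}|^p\,da\,dx\,dt .
\end{equation}
Let $r$ be the largest integer for which $H_1:=H_0K^{-r}\ge\max(1,NT^{-1/100})$. Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]$ and
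$\hat\psi$ supported in $[-1,1]$, and put
$$
\Psi(z)=\psi(z_1T^{-3/4})\,\psi(z_2T^{-3/4})\,\psi(z_3T^{-1/10}).
$$
Then \eqref{501} holds for all $\delta\ge T^{-1/100}$.

Take a base point $(a,x,t)$ in $[0,1]\times[N/20,9N]\times[0.9\,T,2.1\,T]$, and write $\langle\cdot\rangle$ for the mean over base points.
Let $\sU$ consist of the points $u=(x+h)/N$ with $0\le h<H_0$, and let $b_u=w(u)e(ah)(x+h)^{-it}$.
Let $I=[x/N,(x+H_0)/N)$, and let $J$ run over its $K^r$ subintervals of length $H_1/N$. Iterating Lemma \ref{le51} gives
\begin{equation}\label{505}
\big\langle\|f_I\|_p^p\big\rangle\le2C\|\Psi\|_p^p+2^{-r}K^{-r}\sum_J\big\langle\|f_J\|_p^p\big\rangle .
\end{equation}

It remains to compare the sums $G$ with the sums $S$. For $|z_2|\le T^{9/10}$ and $|z_3|\le T^{1/5}$ put
$$
a'=a+z_1/N,\qquad t'=t-2\pi z_2,\qquad x'=x-2\pi Nz_3/t' .
$$
Then $w((x'+h)/N)=w(u)+O(T^{-4/5})$ and
$$
(x'+h)^{-it'}=(x+h)^{-it}\,e\big(z_2\log(Nu)+z_3/u\big)\big(1+O(T^{-3/5})\big).
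$$
Since $N\le T^{1/2}$, it follows that
$$
|G_I(z)|=|S_{H_0}(a',x',t')|+O(1),\qquad|G_J(z)|=|S_{H_1}(a',x'+iH_1,t')|+O(1),
$$
where $J$ is the subinterval with index $i$. For fixed $z$, the map $(a,x,t)\mapsto(a',x',t')$ preserves measure, with $a$ taken modulo $1$.
Its image contains the range of integration in \eqref{504} and lies in $T/2\le t'\le3T$.

Integrate against $|\Psi(z)|^p$. The remaining values of $z$ contribute negligibly, by the decay of $\psi$.
From \eqref{504}, and from Proposition \ref{pr41} with H\"older's inequality, we obtain
$$
\|F_{N,w}\|_{L^p(\Omega)}^p\ll1+\frac{\langle\|f_I\|_p^p\rangle}{\|\Psi\|_p^p},\qquad
\big\langle\|f_J\|_p^p\big\rangle\ll T^\epsilon\|\Psi\|_p^p .
$$
If $H_1=1$ then $\|f_J\|_p\le\|\Psi\|_p$, and \eqref{505} completes the proof. Otherwise $H_1<KNT^{-1/100}$, so $K^r\gg T^{1/100}$.
Then $2^{-r}\ll T^{-\epsilon}$ for some $\epsilon=\epsilon(p)>0$, and \eqref{505} with this $\epsilon$ again completes the proof. \qed

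\section{Martingale Approximation and Gaussian Moments}\label{sec6}

Fix $A_+,A_-\in\CC$ with $|A_+|^2+|A_-|^2=1$, and put
$$
Z(a,c,t)=(A_+\zeta+A_-\hJ\zeta)(\tfrac12+it,a,c).
$$
Norms are now taken on $\Omega$. The reflection $\hJ$ preserves them.

\subsection{Long and short blocks}

Let $B=\lceil L^{1/200}\rceil$. We call a quantity {\em negligible} if it is $O(2^{-\theta B})$ for some $\theta>0$.
A negligible quantity stays negligible when multiplied by a power of $L$.

Let $m$ be the largest integer with $B+m(B^2+B)\le\log_2T-B$. Cut the indices $B\le j<B+m(B^2+B)$ into consecutive runs, of lengths alternately
$B^2$ ({\em long}) and $B$ ({\em short}). This omits $O(B^2)$ of the indices with $1\le2^j\le T$.

Consider either the family of long runs or the family of short runs. Write its members as $j_i\le j<j_i'$ for $1\le i\le m$, so that
$j_{i+1}\ge j_i'+B$. Put
$$
D_i=\sum_{j_i\le j<j_i'}(A_+\Delta_j+A_-\hJ\Delta_j)
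=\sum_{n\in\ZZ}A_{\pm}\,\beta_i(|n+c|)\,e(na)\,|n+c|^{-it},
$$
where $\pm$ is the sign of $n+c$. The function $\beta_i(y)$ lies between $0$ and $y^{-1/2}$ and is supported in $[2^{j_i-1},2^{j_i'}]$.
Theorem \ref{th23} gives
\begin{equation}\label{601}
\|D_i\|_p\ll B^2\qquad(p<12).
\end{equation}
Let $\sigma_i^2=\int_0^\infty\beta_i(y)^2dy=(j_i'-j_i)\log2+O(1)$ and $\sigma^2=\sum\sigma_i^2$. Then
\begin{equation}\label{602}
\sigma^2=L(1+O(1/B))\ \text{ for long runs},\qquad\sigma^2\asymp L/B\ \text{ for short runs}.
\end{equation}

Let $\nu_{i-1}=j_i-\lfloor B/2\rfloor$ for $1\le i\le m$, and $\nu_m=j_m'+B$. Let $\sF_i$ be the $\sigma$-algebra generated by $c$, $t$
and the dyadic intervals in $a$ of length $2^{-\nu_i}$. We define martingale differences, and their sum, by
$$
d_i=\EE(D_i\mid\sF_i)-\EE(D_i\mid\sF_{i-1}),\qquad f=\sum_{i=1}^md_i .
$$

\begin{lemma}\label{le61}
For $4\le p<12$ the following are negligible:
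$$
\|d_i-D_i\|_p,\qquad\|\EE(d_i^2\mid\sF_{i-1})\|_{p/2},\qquad\|\EE(|d_i|^2\mid\sF_{i-1})-\sigma_i^2\|_{p/2}.
$$
\end{lemma}

\begin{proof}
By \eqref{601} these norms are $O(B^4)$ for every $p<12$. By H\"older's inequality it therefore suffices to treat the $L^1$ norms.
Since $\nu_i\ge j_i'+B/2$, we have
$$
\|D_i-\EE(D_i\mid\sF_i)\|_2\ll2^{-\nu_i}\|\partial_aD_i\|_2\ll2^{-B/2}B^2 .
$$

Let $k_0=2^{j_i-B/4}$. For a trigonometric polynomial $Y$ in $a$, let $Y^\flat$ be its part with frequencies $|k|\le k_0$.
A function that is constant on dyadic intervals of length $2^{-\nu}$ has a proportion $O(2^\nu/k_0)$ of its squared $L^2$ norm at frequencies beyond $k_0$.
By duality,
$$
\|\EE(Y-Y^\flat\mid\sF_{i-1})\|_2\ll2^{-B/8}\|Y\|_2 .
$$
We apply this to $D_i$, $D_i^2$ and $|D_i|^2$. As $D_i^\flat=0$, the norm $\|d_i-D_i\|_2$ is negligible. It remains to show that
$(D_i^2)^\flat$ and $(|D_i|^2)^\flat-\sigma_i^2$ are negligible in $L^2$.

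For $|k|\le k_0$, the $k$-th Fourier coefficient of $D_i^2$ is
$$
2A_+A_-\sum_{n>0}\beta_i(y)\beta_i(y')(yy')^{-it},\qquad y=n+c,\quad y'=n-k-c .
$$
Split it into $O(B^2)$ ranges $M\le y<2M$. On each, the numbers $\log(yy')$ are $\gg1/M$ apart, so by \eqref{mv} the mean square is $O(1/M)$.
Summing over $k$ gives $\|(D_i^2)^\flat\|_2^2\ll B^4k_02^{-j_i}$, which is negligible.

The constant coefficient of $|D_i|^2$ is a Riemann sum for $\sigma_i^2$, with error $O(2^{-j_i})$. For $1\le k\le k_0$, the coefficients of
frequency $\pm k$ are bounded combinations of the sums
$$
\sum_y\beta_i(y)\beta_i(y+k)(1+k/y)^{\mp it},
$$
taken over positive $y\in c+\ZZ$ or $y\in-c+\ZZ$, with either sign in the exponent. For $M\le y<2M$ the numbers $\log(1+k/y)$ are $\gg k/M^2$ apart, so the mean square is
$O(1/M+M/kT)$. Since $2^{j_i-1}\le M\le2^{-B}T$, the total over $k$ is $O(B^4(2^{-B/4}+2^{-B}L))$. This is negligible.
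\end{proof}

\subsection{Large values of the martingale}

\begin{lemma}\label{le62}
For either family of runs and $4\le p<12$,
$$
\EE\big(|f|^p\,1_{|f|>\sigma B^{1/4}}\big)\ll LB^{24}.
$$
\end{lemma}

\begin{proof}
Use \eqref{bu} with $\Phi(x)=\min\big(x^p,\,x^q(\sigma B^{1/4})^{p-q}\big)$, where $q>p$ is a large constant. Then $\Phi(x)=x^p$ for $x>\sigma B^{1/4}$.
By Lemma \ref{le61}, $\sum_i\EE(|d_i|^2\mid\sF_{i-1})\le\sigma^2+\rho$ for some $\rho\ge0$ with $\|\rho\|_{p/2}\ll1$.
The first term on the right of \eqref{bu} is therefore
$$
\ll\Phi(\sigma)+\EE\rho^{p/2}\ll\sigma^pB^{(p-q)/4}+1\ll1 .
$$
By \eqref{601}, the second is $O(mB^{2p})=O(LB^{24})$.
\end{proof}

\subsection{Typical values of the martingale}

\begin{lemma}\label{le63}
Take the family of long runs. Let $u:\CC\to\RR$ be a $C^3$ function whose derivatives of order at most $3$ are bounded by $1$. Then
$$
\big\|\EE_t\,u(f/\sigma)-\EE\,u(\sN)\big\|_{L^3([0,1]^2)}\ll B^6L^{-1/2}.
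$$
\end{lemma}

\begin{proof}
Put $x_i=(d_1+\dots+d_i)/\sigma$, and let $u_i(z)$ be the expectation of $u(z+\tau_i\sN)$, where $\tau_i^2=\sigma^{-2}\sum_{l>i}\sigma_l^2$. Then
$$
u(f/\sigma)-\EE\,u(\sN)=\sum_{i=1}^m\big(u_i(x_i)-u_{i-1}(x_{i-1})\big).
$$
Let $\partial,\bar\partial$ be the Wirtinger derivatives. Taylor's formula at $x_{i-1}$ shows that the $i$-th term is
$$
\frac2\sigma\Re(\partial u_i\cdot d_i)
+\frac1{\sigma^2}\Big(\Re(\partial^2u_i\cdot d_i^2)+\partial\bar\partial u_i\cdot(|d_i|^2-\sigma_i^2)\Big)
+O\Big(\frac{|d_i|^3+\sigma_i^3}{\sigma^3}\Big).
$$
The derivatives of $u_i$ here are bounded and $\sF_{i-1}$-measurable.

By \eqref{601} with $p=9$, the error terms have total $L^3(\Omega)$ norm $O(B^6L^{-1/2})$.

By Lemma \ref{le61}, the quadratic expressions in large parentheses differ negligibly in $L^3$ from martingale differences of norm $O(B^4)$.
By \eqref{bu} with $\Phi(x)=x^3$, their sum has norm $O(m^{1/2}B^4)$. They therefore contribute $O(B^4L^{-1/2})$.

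The linear terms become small after averaging over $t$. By Lemma \ref{le61} it suffices to consider $X_i=\EE_t(\partial u_i(x_{i-1})D_i)$.
Fix $c$ and a dyadic interval $I$ of length $2^{-\nu_{i-1}}$. For $a\in I$, the factor $\partial u_i(x_{i-1})$ is a bounded function $h(t)$
independent of $a$. Extend the integral from $I$ to $[0,1]$, keeping $h$ fixed. Parseval's identity gives
$$
\int_I|X_i|^2da\le\sum_{n}\beta_i(|n+c|)^2\,\big|\EE_t\big(h(t)|n+c|^{-it}\big)\big|^2\ll2^{-j_i}.
$$
The last step is the dual form of \eqref{mv}, applied to each sign of $n$ separately; it applies because $|n+c|\le T$.
Summing over $I$ gives $\|X_i\|_2^2\ll2^{-B/2}$. Since also $\|X_i\|_9\ll B^2$, the norm $\|X_i\|_3$ is negligible.
\end{proof}

\subsection{Proofs of Theorems \ref{th21} and \ref{th22}}

Fix $5\le p<12$ and $\eta>0$, and let $a,c\in[\eta,1-\eta]$. Let $f,\sigma$ refer to the long runs and $f',\sigma'$ to the short runs.
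By Lemma \ref{le31}(ii), Theorem \ref{th23} and Lemma \ref{le61},
$$
Z=f+f'+R+O_\eta(1),\qquad\|R\|_p\ll B^2 .
$$
Let $\chi:\CC\to[0,1]$ be smooth, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. Put $f_0=f\,\chi(f/\sigma B^{1/4})$.
By \eqref{602} and Lemma \ref{le62}, applied to both families,
$$
|Z-f|+|Z-f_0|\ll_\eta L^{1/2}B^{-1/4}+\rho,
$$
where $\rho\ge0$ and $\EE\rho^p\ll LB^{24}$. By Markov's inequality, $\EE_t\rho^p\le(L^{1/2}/B)^p$ outside a set of pairs $(a,c)$ of measure
$O(L^{-3/2}B^{36})=O(L^{-1.3})$. Outside this set,
\begin{equation}\label{603}
(\EE_t|Z-f|^p)^{1/p}+(\EE_t|Z-f_0|^p)^{1/p}\ll_\eta L^{1/2}B^{-1/4}.
\end{equation}

Now take $u(z)=|z|^p\chi(z/B^{1/4})^p$, so that $|f_0|^p=\sigma^pu(f/\sigma)$. Its derivatives of order at most $3$ are $O(B^3)$, and
$\EE\,u(\sN)=\Gamma(1+\frac p2)+O(1/B)$. By Lemma \ref{le63} and Chebyshev's inequality,
\begin{equation}\label{604}
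|\EE_t\,u(f/\sigma)-\EE\,u(\sN)|\le1/B
\end{equation}
outside a set of measure $O(L^{-3/2}B^{30})$. Combining \eqref{602}, \eqref{603} and \eqref{604}, we find that
\begin{equation}\label{605}
\frac1T\int_T^{2T}|Z|^p\,dt=\Gamma(1+\tfrac p2)\,L^{p/2}\big(1+O_\eta(L^{-1/800})\big)
\end{equation}
outside a set of measure $O(L^{-1.3})$. The same argument gives \eqref{604} for any fixed $u\in C_c^\infty(\CC)$. With \eqref{603} this yields
\begin{equation}\label{606}
\frac1T\int_T^{2T}u(Z/\sqrt L)\,dt=\EE\,u(\sN)+O_{u,\eta}(L^{-1/800})
\end{equation}
outside a set of measure $O_u(L^{-1.3})$.

Apply these estimates at $T_r=\exp(r^{199/200})$ for $r=1,2,\dots$. The exceptional measures have a finite sum. By the Borel--Cantelli lemma, for almost every
$(a,c)$ both \eqref{605} and \eqref{606} hold at all large $T_r$. Discarding countably many null sets, we may assume this simultaneously for
all rational $p\in[5,12)$ and rational $\eta>0$, for a countable dense set of $u$, and for a countable dense set of $(A_+,A_-)$ that contains $(1,0)$ and $(0,1)$.

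We have $T_{r+1}/T_r=1+O((\log T_r)^{-1/200})$. Given a large $T$, choose intervals $[T_r,2T_r]$ greedily from the top down.
In this way $[0,T]$ can be packed with such intervals, and also covered by them apart from a bounded initial segment. In both cases the total length is
$T(1+O(L^{-1/200}))$ and the lengths decrease geometrically. Hence \eqref{605} holds for all large $T$ with $[0,T]$ in place of $[T,2T]$.
The cases $p=6,8,10$ give the error terms in Theorem \ref{th21}. In the same way \eqref{606} shows that $Z/\sqrt{\log T}$ converges in distribution to $\sN$,
for $t$ uniform in $[0,T]$.

The pair $(\log T)^{-1/2}(\zeta,\hJ\zeta)$ now has bounded $p$-th moments for every $p<12$, and a dense set of its normalized linear combinations converges to $\sN$.
The Cram\'er--Wold theorem gives Theorem \ref{th22}(i). For $2k<12$, a bounded moment of some order $p>2k$ makes the $2k$-th powers uniformly integrable.
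Their means therefore converge to the Gaussian values. This proves Theorem \ref{th22}(ii) and Theorem \ref{th21}. \qed

\section{Concluding Remarks}\label{sec7}

We note three limits of these results.
\begin{itemize}
\item[(1)] The proof exhibits no particular pair $(a,c)$, and it proves nothing new about the Riemann zeta function or its zeros.
Some exceptional set is unavoidable. For example $\zeta(s,\frac12,\frac12)=2^sL(s,\chi_{-4})$ has fourth moment of order $T(\log T)^4$.
For almost every other member of the family the order is $T(\log T)^2$, although the Hecke eigenvalues and the form of the functional equation are the same.

\item[(2)] We do not obtain the expected formula $720\,T(\log T)^6$ for the twelfth moment. Step 3 of Lemma \ref{le51} needs $p<12$.

\item[(3)] The number $12$ corresponds to Weyl's exponent. The function $|\Delta_j|$ is essentially constant on boxes of dimensions
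$2^{-j}\times2^j/T\times1$, which have measure $T^{-2}$ in $\Omega$. An $L^p$ bound of the kind in Theorem \ref{th23} thus has the strength of a pointwise bound
$t^{2/p+\epsilon}$ for all parameters. Any $p>12$ would go below the exponent $\frac16$, and arbitrarily large $p$ would amount to the Lindel\"of hypothesis
for the whole family.
\end{itemize}

\end{document}
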